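\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem*{remark}{Remark}

\def\d{{\rm d}}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\H{\mathbb{H}}
\def\w{\wedge}
\def\eps{\epsilon}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cU{\mathcal{U}}
\DeclareMathOperator\GG{G}
\DeclareMathOperator\Sp{Sp}
\DeclareMathOperator\res{res}

\begin{document}

\title{Coassociative Cycles near Lawson--Osserman and Nodal Singularities: Uniqueness and Moduli}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We determine all coassociative integral cycles near a compact coassociative 4-fold whose singularities are modelled on the Lawson--Osserman cone or on complex quadric cones satisfying a spectral condition. Periods identify these cycles with an open piece of $\R^{b^2_+}$ cut down by one inequality for each Lawson--Osserman point. No unobstructedness is assumed, and the description persists when the $\GG_2$ structure is perturbed. We also prove that the Harvey--Lawson smoothings of the Lawson--Osserman cone are unique among coassociative currents. This settles two problems of Lotay. As consequences, McLean's theorem extends to nodal coassociative 4-folds, and a rigid coassociative 4-fold can disappear in a one-parameter family of closed $\GG_2$ structures.
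\end{abstract}

\section{Introduction}

A coassociative 4-fold is a 4-dimensional submanifold of a 7-manifold on which a given $\GG_2$ structure $\varphi$ vanishes. When $\varphi$ is closed, the compact ones move in smooth moduli spaces \cite{McLean}. These spaces need not be compact, and their boundaries must be understood if coassociative 4-folds are to be counted or assembled into fibrations. Integral currents supply a compactification but no description of it. Gluing theorems, such as those of Lotay \cite{LotayDesing,Lotay} and their associative and Cayley counterparts \cite{Bera,Englebert}, construct some smooth 4-folds near a singular one. They do not exclude other nearby currents, and they say nothing when their matching conditions fail.

Lotay \cite[\S5.2]{Lotay} raised two problems about the Lawson--Osserman cone \cite{LO}. The first asks whether its smoothings found by Harvey and Lawson \cite{HL} are the only asymptotically conical ones. The second asks whether the coassociative currents near a compact 4-fold $N$ with such a singularity form a collar $\mathcal{M}(N)\times[0,\tau)$, where $\mathcal{M}(N)$ consists of the singular deformations of $N$. In this article we solve both problems, and we describe the neighbourhood of $N$ even when gluing is obstructed. We also treat nodes, the singularities that occur in coassociative $K3$ fibrations \cite{Kovalev,Englebert}.

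\medskip

Our \emph{model cones} are the Lawson--Osserman cone and the \emph{admissible} quadric cones $\{\Phi=0\}\subseteq\C^3\subseteq\R^7$. Admissible means that the conic $\{\Phi=0\}\subseteq\C\mathbb{P}^2$ is smooth and its Laplacian has first nonzero eigenvalue greater than $3$. This is an open condition, and the eigenvalue is $4$ for $z_1^2+z_2^2+z_3^2$. A \emph{node} will mean a singularity modelled on such a cone. The \emph{smoothings} of the model cones are the Harvey--Lawson 4-folds and the affine quadrics $\{\Phi=b\}$ with $b\neq0$. (Precise definitions are in \S2.)

\begin{thm}\label{uniq}
Let $A$ be a coassociative current in $\R^7$ which has a model cone $C$, with multiplicity one, as a tangent cone at infinity. Then $A$ is a translate of $C$ or of one of its smoothings.
\end{thm}

Now let $(M,\varphi)$ be an almost $\GG_2$ manifold, so that $\d\varphi=0$. Let $N\subseteq M$ be a compact coassociative 4-fold with Lawson--Osserman singularities at $z_1,\ldots,z_k$ and nodes at $z_{k+1},\ldots,z_n$, all with rate $\mu\in(1,2)$. Fix $a\in(0,\mu-1)$. Write $\hat N$ for the smooth part of $N$ and $\cH^2_+$ for the space of closed self-dual $L^2$ forms on $\hat N$, which has dimension $b^2_+(\hat N)$.

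Set $V_i=\R$ for $i\leq k$ and $V_i=\C$ for $i>k$. The leading coefficient of a form at $z_i$ defines a linear \emph{residue} $\res_i:\cH^2_+\to V_i$. A coassociative cycle $T$ near $N$ has a \emph{period} $p(T)\in\cH^2_+$, obtained by restricting a primitive of the $\GG_2$ structure to $T$ (see \S\ref{periods}). Our main result is the following.

\begin{thm}\label{main}
Given $\eps>0$, there are a neighbourhood $\cU$ of $N$ in the space of integral cycles and a ball $B\subseteq\cH^2_+$ about $0$, of radius $\rho$, with the following property. Let $\eta$ be a 2-form which is sufficiently small in $C^{1,a}$. Then there are functions $f_i:B\to V_i$, with $f_i-\res_i$ bounded by $\eps\rho$ and $\eps$-Lipschitz, such that:
\begin{itemize}
\item[\emph{(a)}] $p$ is a homeomorphism from the set of $(\varphi+\d\eta)$-coassociative cycles $T\in\cU$ with $p(T)\in B$ onto
$$\{x\in B\,:\,f_1(x)\geq0,\ldots,f_k(x)\geq0\}.$$
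\item[\emph{(b)}] Each such $T$ has multiplicity one and is smooth away from small balls about the $z_i$. If $f_i(p(T))=0$, it has exactly one singularity near $z_i$, which is conical and of the same type as $z_i$. Otherwise it is smooth near $z_i$, and is modelled there on a small smoothing of the cone.
\end{itemize}
If $\eta=0$ then $f_i(0)=0$.
\end{thm}

\begin{cor}\label{maincor}
The following hold for $\varphi$ and for every $\varphi+\d\eta$ as above.
\begin{itemize}
\item[\emph{(a)}] If $N$ has only nodes, the coassociative cycles near $N$ form a non-empty topological manifold of dimension $b^2_+(\hat N)$.
\item[\emph{(b)}] If $(\res_1,\ldots,\res_n)$ is surjective, they form a space homeomorphic to
$$[0,\infty)^k\times\C^{n-k}\times\R^{b^2_+(\hat N)-2n+k},$$
in which the cycles singular near $z_i$ are those with $i$th coordinate zero.
\end{itemize}
\end{cor}

Part (a) extends McLean's theorem to nodal 4-folds with no transversality hypothesis. Part (b) with $k=n=1$ is the collar proposed by Lotay, and its hypothesis is then his matching condition. When that condition fails the picture can be quite different.

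\begin{prop}\label{examples}
\begin{itemize}
\item[]
\item[\emph{(a)}] There are closed $\GG_2$ structures $\varphi_t$, varying smoothly with $t$ and only on a compact set, and a $\varphi_0$-coassociative 4-fold $N$ with one Lawson--Osserman point, such that the coassociative cycles near $N$ are: none for $t<0$, only $N$ for $t=0$, and a single smooth rigid $\overline{\C\mathbb{P}}{}^2$ for $t>0$.
\item[\emph{(b)}] For every $n$ there is a compact manifold with holonomy $\GG_2$ containing a coassociative 4-fold with exactly $n$ nodes, near which the space of coassociative cycles is as in Corollary \ref{maincor}(b).
\end{itemize}
\end{prop}

By (a), no local count of rigid coassociative 4-folds with nonzero weights is invariant under deformations of closed $\GG_2$ structures. The ambient manifold in (a) is not compact. We do not know whether a Lawson--Osserman point occurs in a compact manifold with holonomy $\GG_2$.

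The closest earlier result is due to Imagi \cite{Imagi}. He classified the special Lagrangian varifolds asymptotic to the Harvey--Lawson $T^2$-cone, and proved that Joyce's gluing is surjective near a 3-fold with one such singular point in a fixed ambient structure. Related uniqueness and regularity theorems for other cones appear in \cite{ES,EFM,LW}. Ding and Zhang \cite{DZ} recently found the optimal decay of minimal submanifolds asymptotic to the Lawson--Osserman cone. Theorem \ref{uniq} is false for minimal submanifolds, because of the entire graphs of Ding and Yuan \cite{DY}.

We use the spectral picture of \cite{LotayStab}, the decay argument of Allard and Almgren \cite{AA}, and a bubbling analysis like those of \cite{Imagi,ES}. The idea of extending symmetries from a cone to its smoothings comes from \cite[Proposition 9.1]{LotayAC} and \cite{Imagi}. Periods of smooth coassociative 4-folds were studied by Baraglia \cite{Baraglia}.

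The new ingredient is a comparison of two coassociative cycles. Their difference is encoded by a 2-form which is exactly closed and almost self-dual. Its helicity on the links is monotone along each neck, and is non-negative at the inner end because the smoothings have negative definite intersection forms. The periods therefore control the whole difference. Existence then follows by a continuity argument, with no gluing analysis.

The paper is organised as follows.
\begin{itemize}
\item In \S2 we describe the model cones and introduce flux and helicity.
\item In \S3 we prove Theorem \ref{uniq} and find the shape of every cycle near $N$.
\item In \S4 we define periods and residues and prove the comparison estimate.
\item In \S5 we prove Theorem \ref{main} and construct the examples.
\end{itemize}

\section{Foundations}

Throughout, $r=|x|$ and $s=\log r$ on $\R^7$, and $K$ denotes a constant which may change from line to line. All $\GG_2$ structures are smooth, although we measure them in weak norms.

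\subsection{Basic definitions}

We take
$$\varphi_0=\d x_{123}+\d x_{145}+\d x_{167}+\d x_{246}-\d x_{257}-\d x_{347}-\d x_{356}$$
as the standard structure on $\R^7$. A $\GG_2$ structure $\varphi$ determines a metric and a 4-form $\psi=*\varphi$ of comass one. A 4-plane $\Pi$ is \emph{coassociative} if $\varphi|_\Pi=0$, and we orient it so that $\psi|_\Pi$ is its volume form. A 3-plane lies in at most one coassociative plane. The map $v\mapsto(v\lrcorner\varphi)|_\Pi$ vanishes on $\Pi$ and takes $\Pi^\perp$ conformally onto the self-dual 2-forms. See \cite{HL,McLean} for these facts.

\begin{dfn}
A \emph{coassociative current} is a locally integral 4-current without boundary whose oriented tangent planes are coassociative almost everywhere. It is a \emph{cycle} if its support is compact. It has a \emph{conical singularity} at $z$, with cone $C$ and rate $\mu$, if in coordinates centred at $z$ with $\varphi(0)=\varphi_0$ it is, near $z$, the multiplicity one graph of a normal field $u$ on $C$ with $|\nabla^ju|=O(r^{\mu-j})$ for all $j$.
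\end{dfn}

Cycles near $N$ are taken to be supported in a fixed compact neighbourhood of $N$ and carry the flat topology. Norms of forms are taken over a slightly larger compact set. If $T$ is coassociative for a structure close to $\varphi$ then $\mathbf{M}(T)\leq2T(\psi)$, so a flat bound on $T$ gives a mass bound.

\begin{prop}\label{gmt}
Let $\GG_2$ structures $\varphi_j$ be locally bounded in $C^{0,a}$ and converge locally uniformly to $\varphi$. Let $T_j$ be $\varphi_j$-coassociative currents with locally bounded mass.
\begin{itemize}
\item[\emph{(a)}] The mass ratios of the $T_j$ in small balls are locally uniformly bounded. A subsequence converges to a $\varphi$-coassociative current $T$, and the masses and supports converge.
\item[\emph{(b)}] Near a point where $T$ is a multiplicity one submanifold, the $T_j$ are eventually smooth multiplicity one graphs. They are bounded in $C^{1,a'}$ for some $a'>0$ and converge in $C^1$.
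\end{itemize}
\end{prop}

\begin{proof}
A limit $T$ exists by Federer--Fleming compactness. For a test function $\chi\geq0$,
$$\|T\|(\chi)\leq\liminf\|T_j\|(\chi)=\lim T_j(\chi\psi_j)=T(\chi\psi)\leq\|T\|(\chi).$$
So $T$ is coassociative and the masses converge.

In a coordinate ball $B$ of radius $r$, compare $\psi_j$ with its constant value at the centre, which is closed. This gives
$$\mathbf{M}(T_j\llcorner B)\leq(1+Kr^a)\,\mathbf{M}(T_j\llcorner B+S)$$
for every cycle $S$ in $\bar B$. Thus the $T_j$ are uniformly almost minimizing. Almost monotonicity gives upper and lower density bounds, hence the rest of (a).

By \cite{Bombieri,DS}, an almost minimizing current with degree one and small excess in a small cylinder is a $C^{1,a'}$ graph in the interior, with uniform estimates. This gives (b), and smoothness follows by elliptic regularity.
\end{proof}

We need McLean's theorem with parameters \cite[\S4]{McLean}, \cite[\S12.3]{JoyceRiem}.

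\begin{thm}\label{mclean}
Let $X$ be a smooth compact coassociative 4-fold for a closed $\GG_2$ structure $\varphi$, and let $E$ be a finite-dimensional space of 2-forms. The pairs $(X',e)$ near $(X,0)$, with $e\in E$ and $X'$ coassociative for $\varphi+\d e$, form a manifold of dimension $b^2_+(X)+\dim E$.
\end{thm}

\subsection{Self-dual 2-forms and tubular neighbourhoods}

We identify a tubular neighbourhood of a 4-fold with a fibrewise convex open set in a vector bundle, so that nearby 4-folds are graphs of sections. For a cone $C$ with smooth link we use the normal bundle and the map
$$(x,u)\mapsto|x|\,\frac{x+u}{|x+u|},$$
which preserves $r$ and commutes with dilations. We write $|u|_1$ for the supremum of $|u|/r+|\nabla u|$ at a given radius. A nearby cone $C'$ is the graph of a homogeneous section $u_{C'}$. For $\hat N$ we use a tubular neighbourhood which agrees with that of the cone near each singular point. There $N$ is the graph of a section $u_N$.

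\begin{dfn}
The \emph{flux} from a section $u$ to a section $u'=u+v$ is
$$\beta(u,u')=\int_0^1(u+\theta v)^*(v\lrcorner\varphi)\,\d\theta .$$
\end{dfn}

The homotopy formula gives $\d\beta=u'^*\varphi-u^*\varphi$ when $\varphi$ is closed. So the flux between coassociative graphs is closed. If $\varphi=\d\vartheta$, then $\beta$ differs from $u'^*\vartheta-u^*\vartheta$ by an exact form.

Suppose that $u$ and $u'$ are within $\eps$ of a section $u_0$ in the scale-invariant $C^1$ norm. Suppose also that the graph of $u_0$ is coassociative for a structure $\tilde\varphi$ with $|\varphi-\tilde\varphi|\leq\eps$. Then $|\beta-u_0^*(v\lrcorner\tilde\varphi)|\leq K\eps|v|$. For small $\eps$ it follows that, in the metric of the graph of $u_0$,
\begin{equation}\label{flux}
K^{-1}|v|\leq|\beta|\leq K|v|\quad\text{and}\quad|\beta^-|\leq K\eps|\beta|,
\end{equation}
where $\beta^-$ is the anti-self-dual part. No derivative of $v$ or $\varphi$ enters these estimates.

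\subsection{The model cones}

Write $\R^7=\operatorname{Im}\H\oplus\H$. The group $\Sp(1)\subseteq\GG_2$ acts by $(y,x)\mapsto(qy\bar q,x\bar q)$. Let $\Phi(y,x)=|y|^{1/2}(4|y|^2-5|x|^2)$ and fix a unit vector $\mathbf{e}\in\operatorname{Im}\H$. For $b\in\R$, let $A_b$ be the union of the orbits of those points $(\sigma\mathbf{e},\tau)$, with $\sigma>0$ and $\tau\geq0$, at which $\Phi=b$. These sets are coassociative \cite[Theorem IV.3.2]{HL}.
\begin{itemize}
\item The closure of $A_0$ is the \emph{Lawson--Osserman cone}. It is a Lipschitz graph over $\H$ with link $S^3$.
\item For $b>0$, $A_b$ is a \emph{smoothing}. It is the plane bundle over $S^2$ with Euler number $-1$ (see \cite[Proposition 9.3]{LotayAC} and \cite[\S5.2]{Lotay}).
\item For $b<0$, $A_b$ is smooth and connected. It has one end asymptotic to the cone and a second end asymptotic to $\H$.
\end{itemize}
In this case we set $\nu=\frac12$, $V=\R$ and $V^+=[0,\infty)$.

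A unit vector $\mathbf{n}\in\R^7$ identifies $\mathbf{n}^\perp$ with $\C^3$, and the coassociative planes in $\mathbf{n}^\perp$ are the complex ones. Let $\Phi$ be a nondegenerate quadratic form on $\C^3$, extended to $\R^7$ by projection, and put $A_b=\{x\in\C^3:\Phi(x)=b\}$. The cone $A_0$ has link $\R\mathbb{P}^3$. For $b\neq0$ the \emph{smoothing} $A_b$ is the plane bundle over $S^2$ with Euler number $-2$. In the definition of admissibility, the conic carries the metric for which the Hopf map from the link is a Riemannian submersion. In this case we set $\nu=1$ and $V=V^+=\C$.

Let $\cC$ be the manifold of all $\GG_2$ images of the model cones. For $C=A_0\in\cC$ with link $\Sigma$, we have in both cases $b^1(\Sigma)=0$ and
$$tA_b=A_{t^{3-\nu}b}.$$
The smoothings are the $A_b$ with $b\in V^+\setminus\{0\}$, and their intersection forms are negative definite.

Self-duality and the $L^2$ norm of 2-forms are conformally invariant, so we identify $C\setminus\{0\}$ with the cylinder $\R\times\Sigma$. Let $D=*\d$ act on coclosed 1-forms on $\Sigma$. It is self-adjoint, with discrete spectrum and no kernel. The homogeneous closed self-dual forms are the forms $\d(e^{\lambda s}\gamma)$ with $D\gamma=\lambda\gamma$. They correspond to normal fields of size $r^{\lambda-2}$.

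The next result is essentially contained in \cite[\S\S5--6]{LotayStab}. We include a short proof.

\begin{prop}\label{spec}
The eigenvalues of $D$ in $(0,3]$ are $\nu$, $2$ and $3$. The corresponding normal fields are precisely those obtained by varying $b\in V$, by translating $C$, and by moving $C$ in $\cC$. The stabilizer of the Lawson--Osserman cone in $\GG_2$ has Lie algebra $\mathfrak{u}(2)$.
\end{prop}

\begin{proof}
Each link has a unit Killing field $\xi$ with $D\xi=\kappa\xi$ for a constant $\kappa$. Let $D\gamma=\lambda\gamma$ and $\phi=\langle\gamma,\xi\rangle$. Taking the divergence of $\mathcal{L}_\xi\gamma=\lambda*(\gamma\w\xi)+\d\phi$ gives
$$\Delta\phi=\lambda(\lambda-\kappa)\phi .$$
Call $\gamma$ horizontal if $\phi=0$.

For a quadric, $\xi$ is the Hopf field and $\kappa=2$. On functions of Hopf weight $m\neq0$ we have $\Delta\geq m^2+2|m|$, with equality only for holomorphic or antiholomorphic ones. By admissibility, the eigenvalues of $\Delta$ in $[0,3]$ are therefore $0$ and $3$, with multiplicities $1$ and $6$. Horizontal eigenforms give real parts of holomorphic 2-forms on $C\setminus\{0\}$. These are polynomials of degree $\lambda-1$ times the Poincar\'e residue of $\d z_1\w\d z_2\w\d z_3/\Phi$. They span spaces of real dimension $2,6,10$ for $\lambda=1,2,3$. The multiplicities of $\lambda=1,2,3$ are thus at most $2,7,16$. The listed deformations attain these bounds.

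The Lawson--Osserman link is the Berger sphere $\frac83(\sigma_1^2+\sigma_2^2)+\frac49\sigma_3^2$, where the $\sigma_l$ are a unit coframe of the round sphere. The invariant eigenvalues of $D$ are $\frac12,3,3$ up to a common sign. Varying $b$ gives the invariant eigenvalue $+\frac12$, so $\kappa=\frac12$. The eigenvalues of $\Delta$ are
$$\tfrac38l(l+2)+\tfrac{15}8m^2,\qquad m=-l,-l+2,\ldots,l,$$
each with multiplicity $l+1$. Those not exceeding $\frac{15}2$ are $0,3,\frac{15}2$, with total multiplicities $1,7,8$. They correspond to $\lambda=\frac12,2,3$.

A horizontal eigenform is also one for the round metric, with eigenvalue $\frac23\lambda$. It therefore gives a holomorphic 2-form on $\C^2$ of that weight. So $\lambda\geq3$, with real dimension $2$ at $\lambda=3$. The multiplicities are thus at most $1,7,10$. The stabilizer of $C$ acts effectively on $\Sigma$, whose isometry algebra is $\mathfrak{u}(2)$, so the $\GG_2$ orbit of $C$ has dimension at least $10$. Hence all the bounds are attained.
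\end{proof}

We identify $V$ with the $\nu$-eigenspace by $b\mapsto\gamma_b$, where $\d(e^{\nu s}\gamma_b)$ is the leading term at infinity of the flux from $C$ to $A_b$.

\subsection{Helicity}

Since $b^1(\Sigma)=0$, a closed 2-form on a piece of the cylinder can be written as
$$\beta=\d s\w(\dot\gamma+\d_\Sigma g)+*D\gamma$$
with $\gamma(s)$ coclosed. Let $\|\cdot\|$ be the $L^2$ norm on $\{s\}\times\Sigma$ and put $h=\dot\gamma-D\gamma$. Then
\begin{equation}\label{h}
\|h\|^2+\|\d_\Sigma g\|^2=2\|\beta^-\|^2.
\end{equation}

\begin{dfn}
The \emph{helicity} of $\beta$ is $F(s)=\int_\Sigma\gamma\w\d_\Sigma\gamma=\langle\gamma,D\gamma\rangle$. Its \emph{coefficient} $c(s)\in V$ is $e^{-\nu s}$ times the projection of $\gamma(s)$ to the $\nu$-eigenspace.
\end{dfn}

The helicity can be computed from any primitive of $\beta|_{\{s\}\times\Sigma}$, and $|F|\leq K\|\beta\|^2$. Let $Y$ be a compact oriented 4-manifold bounded by rational homology spheres. Then $H^2(Y;\R)$ has a nondegenerate intersection form. If $\beta$ is closed on $Y$ and $\beta=\d\gamma$ on $\partial Y$, Stokes' theorem gives
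\begin{equation}\label{stokes}
\int_Y\beta\w\beta=[\beta]^2+\int_{\partial Y}\gamma\w\d\gamma .
\end{equation}
The boundary term is $+F$ at an outer boundary and $-F$ at an inner one.

The leading term at infinity of the flux from $A_b$ to $A_{b'}+y$ is $(y\lrcorner\varphi_0)|_C$ if $y\neq0$, and $\d(e^{\nu s}\gamma_{b'-b})$ if $y=0$. So, unless $y=0$ and $b=b'$, its helicity satisfies
\begin{equation}\label{models}
F(s)\sim\begin{cases}K e^{4s}&\text{if }y\neq0,\\ K e^{2\nu s}&\text{if }y=0,\end{cases}\qquad\text{as }s\to\infty,\text{ with }K>0.
\end{equation}

\begin{lem}\label{hel}
Let $\beta$ be closed on $(s_1,s_2]\times\Sigma$, where $s_1\geq-\infty$. Suppose $|\beta^-|\leq\eps(s)|\beta|$, where $\eps\leq\frac1{10}$ and $\log\eps$ is $1$-Lipschitz.
\begin{itemize}
\item[\emph{(a)}] We have $\dot F\geq\frac13\|\beta\|^2$.
\item[\emph{(b)}] Suppose also that $F\geq0$, that $F(s_2)\leq d^2e^{2\nu s_2}$ and that $\int\eps\leq\Lambda$. Then
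$$F(s)\leq Kd^2e^{2\nu s}\quad\text{and}\quad|c(s)-c(s')|\leq Kd\int_{s'}^{s+1}\eps,$$
the second for $s_1<s'\leq s\leq s_2-1$. Here $K$ depends only on $\Lambda$.
\end{itemize}
\end{lem}

\begin{proof}
From \eqref{h} we get $\|\beta\|\leq2\|D\gamma\|$ and $\|h\|\leq3\eps\|D\gamma\|$. Hence
$$\dot F=2\langle D\gamma,D\gamma+h\rangle\geq2(1-3\eps)\|D\gamma\|^2,$$
which gives (a). Since $\nu$ is the least positive eigenvalue, $\|D\gamma\|^2\geq\nu F$. Integrating $\dot F\geq2\nu(1-3\eps)F$ gives the first bound in (b). By (a) we then have $\int_s^{s+1}\|\beta\|^2\leq Kd^2e^{2\nu s}$. Finally $|\dot c|\leq Ke^{-\nu s}\|h\|\leq K\eps e^{-\nu s}\|\beta\|$, and we sum over unit intervals.
\end{proof}

In the next lemma, $O(\cdot)$ refers to the $L^2$ norm on $[s,s+1]\times\Sigma$.

\begin{lem}\label{asym}
Let $\beta$ be closed on $[0,\infty)\times\Sigma$. Suppose $|\beta^-|\leq Ke^{-\delta s}|\beta|$ and $\beta=O(e^{\lambda s})$, with $\delta>0$ and $\lambda<3$. Then for some $\delta'>0$, either $\beta=O(e^{-\delta's})$ or
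$$\beta=\d(e^{\kappa s}\gamma_0)+O(e^{(\kappa-\delta')s}),$$
where $\kappa\in\{\nu,2\}$, $\gamma_0\neq0$ and $D\gamma_0=\kappa\gamma_0$.
\end{lem}

\begin{proof}
By \eqref{h}, both $h$ and $\d_\Sigma g$ are $O(e^{(\lambda-\delta)s})$. Choose $\lambda'\in(\lambda-\delta,\lambda-\delta/2)$ outside the spectrum. Solve $\dot\gamma'-D\gamma'=h$ mode by mode, integrating from $\infty$ for eigenvalues above $\lambda'$ and from $0$ for the others. This gives $\int e^{-2\lambda's}\|D\gamma'\|^2\d s<\infty$. The difference $\gamma-\gamma'$ is a sum of exponential solutions with exponents at most $\lambda$.

So $\beta$ is a finite sum of homogeneous terms with exponents in $(\lambda',\lambda]$, up to $O(e^{\lambda's})$. If there are no such terms, repeat with $\lambda'$ in place of $\lambda$. We stop on finding a term or when the exponent is negative. Proposition \ref{spec} identifies the possible positive exponents.
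\end{proof}

\section{Degeneration: geometry}

In this section we show that a coassociative cycle near $N$ can look only like a cone or a smoothing near each $z_i$.

\subsection{Necks}

\begin{prop}\label{neck}
Given $C\in\cC$, there are $\eps_0>0$, $\delta\in(0,a]$ and $K$ with the following property. Let $\varphi'$ be a closed $\GG_2$ structure on $B_{r_2}$ with $\varphi'(0)=\varphi_0$ and $r_2^a[\varphi']_a\leq\eps_0$. Let $u$ be a section over $r_1<r<r_2$ with $|u|_1\leq\eps_0$ and $\varphi'$-coassociative graph. Then there is $C'\in\cC$ near $C$ with
\begin{equation}\label{decay}
|u-u_{C'}|_1\leq K\big((r/r_2)^\delta+(r_1/r)^\delta\big).
\end{equation}
We allow $r_1=0$, and we allow $r_2=\infty$ if $\varphi'=\varphi_0$.
\end{prop}

\begin{proof}
Let $\cE(s)$ be the least $L^2$ norm of $(u-u_{C'})/r$ on $[s-1,s+1]\times\Sigma$, as $C'$ ranges over a fixed compact neighbourhood of $C$ in $\cC$. We claim that, for suitable $L$, $\eps_0$ and $K$,
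\begin{equation}\label{step}
\cE(s)\leq\tfrac12\max_{|s'-s|\leq L}\cE(s')+K(e^s/r_2)^a
\end{equation}
whenever $s$ is more than $L+1$ from the ends of the interval.

Suppose that for a given $L$ this fails with $\eps_0=1/j$ and $K=j$, for every $j$. Rescale so that $s=0$. Write $\cE_j=\cE(0)$ and let $C_j\to C$ be minimizing cones. Minimizing cones at overlapping intervals differ by at most a multiple of the two values of $\cE$. So $v_j=(u_j-u_{C_j})/\cE_j$ satisfies
\begin{equation}\label{linear}
\|v_j/r\|_{L^2([s-1,s+1]\times\Sigma)}\leq K(1+|s|)\qquad\text{for }|s|\leq L,
\end{equation}
with $K$ independent of $L$. On $B_{e^{L+1}}$ we have $\varphi'-\varphi_0=\d\eta_j$ with $|\eta_j|=o(\cE_j)$.

Add $u_j^*\eta_j$ to the $\varphi_0$-flux from $C_j$ to $u_j$, and divide by $\cE_j$. The resulting forms $\beta_j$ are closed and bounded in $L^2$. By \eqref{flux}, $\beta_j^-\to0$ in $L^2$. By \eqref{h} and the interior estimate for $\partial_s-D$, a subsequence converges strongly in $L^2_{\rm loc}$ to a closed self-dual form. Hence $v_j$ converges strongly to the corresponding normal field $v$.

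Now $v/r$ is a sum of terms proportional to $e^{(\lambda-3)s}$, which are orthogonal on each slice. It has norm one on $[-1,1]\times\Sigma$. By the minimality of $C_j$ and Proposition \ref{spec}, there is no term with $\lambda=3$. So $v/r$ grows at a definite exponential rate in at least one direction. For large $L$ this contradicts \eqref{linear}, and \eqref{step} follows.

Assume that $0<r_1<r_2<\infty$. Choose $\delta\leq a$ with $e^{\delta L}\leq\frac32$, and let $\phi(s)$ be the bracket in \eqref{decay}. Applying \eqref{step} at a maximum of $\cE/\phi$ gives $\cE\leq K\phi$. Let $C'$ be the minimizing cone at the midpoint of the interval. Summing the changes in the minimizing cones gives \eqref{decay} in $L^2$. Interpolation with the $C^{1,a'}$ estimate of Proposition \ref{gmt} gives it in $C^1$, with a smaller $\delta$. For infinite intervals, exhaust by finite ones and pass to a limit of the cones.
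\end{proof}

We take $\eps_0$ so small that sections with $|u|_1\leq\eps_0$ satisfy \eqref{flux} with $|\beta^-|\leq\frac1{10}|\beta|$, whether we use the metric of $C$ or that of $N$.

\subsection{Uniqueness of the smoothings}

\begin{proof}[Proof of Theorem \ref{uniq}]
The current $A$ is area-minimizing. By Simon's uniqueness theorem for multiplicity one tangent cones with smooth link \cite[Part II, \S5]{Simon}, outside a ball it is the graph of a section $u$ over $C$ with $|u|_1\to0$. Proposition \ref{neck} gives $|u|_1=O(r^{-\delta})$.

\emph{Quadric cones.} Apply Lemma \ref{asym} to the flux from $C$ to $A$. By Proposition \ref{spec}, there is $y\in\R^7$ such that $u-y^\perp$ tends to zero in mean square on dyadic annuli. Since $\mathbf{n}$ is normal to $C$, the affine function $\phi=\langle x-y,\mathbf{n}\rangle$ satisfies
$$r^{-4}\int_{B_r}\phi^2\,\d\|A\|\to0\qquad\text{as }r\to\infty.$$
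This quantity is non-decreasing, because $\phi^2$ is subharmonic on $A$. Hence $A-y$ lies in $\C^3$.

It is therefore a positive holomorphic chain \cite{King}. It has density $2$ at infinity, so it is algebraic of degree $2$ \cite{Stoll}. The leading part of its equation is a multiple of $\Phi$, and completing the square finishes this case.

\emph{The Lawson--Osserman cone.} Let $\mathfrak{k}=\mathfrak{u}(2)\ltimes\R^7$, an $11$-dimensional algebra of vector fields preserving $\varphi_0$. For $\xi\in\mathfrak{k}$, the form $\alpha_\xi=(\xi\lrcorner\varphi_0)|_A$ is closed and self-dual. The normal part of $\xi$ along $A$ is $O(r^{1-\delta})$, so Lemma \ref{asym} applies to $\alpha_\xi$.

Requiring the terms with exponents $2$ and $\frac12$ to vanish imposes at most $7+1$ linear conditions. So $\alpha_\xi=O(e^{-\delta's})$ for $\xi$ in a subspace of dimension at least $3$. The form $\xi\lrcorner\varphi_0$ is exact on $\R^7$, so Stokes' theorem for currents gives
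$$\int_{B_r}|\alpha_\xi|^2\,\d\|A\|=F(\log r).$$
For $\xi$ in our subspace the right side tends to zero along a sequence. Hence $\xi$ is tangent to $A$.

The elements of $\mathfrak{k}$ tangent to the end of $A$ form a subalgebra. It contains no nonzero translation, since none is tangent to $C$. It therefore embeds in $\mathfrak{u}(2)$ with dimension at least $3$, and so contains a lift of $\mathfrak{sp}(1)$. This lift generates a compact group, which has a fixed point. After a translation, the end of $A$ is $\Sp(1)$-invariant.

The tangent plane of an invariant coassociative 4-fold is determined by the tangent 3-plane of the orbit. Such 4-folds therefore project to integral curves of a line field on the orbit space. As $\mathbf{e}$ and $b$ vary, the Harvey--Lawson 4-folds foliate the region where $x$ and $y$ are nonzero, so they give all the integral curves. The asymptotic cone determines $\mathbf{e}$. Thus the end of $A$ is an end of $A_b$ for some $b\in\R$.

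The singular set of $A$ has dimension at most $2$ \cite{Almgren}, so it does not disconnect $A_b$. The regular part of $A$ is real analytic, so $A_b$ lies in the support of $A$. This excludes $b<0$, for which $A_b$ has a second end. For $b\geq0$, the difference $A-A_b$ is a compactly supported coassociative cycle in $\R^7$. Its mass is the integral of the exact form $*\varphi_0$, so it vanishes.
\end{proof}

\subsection{Bubbling}

A \emph{solution} is a pair $(T,\eta)$ in which $T$ is a $(\varphi+\d\eta)$-coassociative cycle. We give $\eta$ the $C^{1,a}$ topology.

Fix a singular point $z$ of $N$, with cone $C$ and coordinates as in \S2.1. Given $\varphi'$ near $\varphi$ and $y$ near $z$, the \emph{chart at $y$} is $x\mapsto y+Lx$. Here $L^*\varphi'(y)=\varphi_0$, and $L$ is a fixed smooth function of $\varphi'(y)$ which is the identity at $\varphi_0$.

Choose $r_0$ so small that the balls $B_{4r_0}$ about the $z_i$ are disjoint and $|u_N|_1\leq\eps_0/4$ on them. We also require that every $\varphi'$ near $\varphi$ satisfies the hypothesis of Proposition \ref{neck} in these charts, with $r_2=r_0$. We are free to decrease $r_0$.

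We say that $T$ is \emph{graphical about $y$ down to $t$} if, in the chart at $y$, its restriction to $\{t<r<r_0\}$ is the multiplicity one graph of a section with $|u|_1\leq\eps_0$.

\begin{prop}\label{bubble}
Let $(T_j,\eta_j)\to(N,0)$ be solutions. After passing to a subsequence, there are $y_j\to z$ and $t_j\to0$ with the following properties.
\begin{itemize}
\item[\emph{(a)}] $T_j$ is graphical about $y_j$ down to $t_j$, and the cones $C_j$ given by Proposition \ref{neck} converge to $C$.
\item[\emph{(b)}] Either $t_j=0$ and $T_j$ has a conical singularity at $y_j$, or $t_j>0$ and, in the chart at $y_j$, $t_j^{-1}T_j$ converges in $C^1_{\rm loc}$ to a smoothing $A_b$ of $C$.
\item[\emph{(c)}] Let $\sigma_j\to0$ with $\sigma_j\geq t_j$, and let $y_j'=y_j+O(\sigma_j)$. Then for some $R$ and all large $j$, $T_j$ is graphical about $y_j'$ down to $R\sigma_j$.
\end{itemize}
\end{prop}

\begin{proof}
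For $y$ in a small closed ball about $z$, let $t_j(y)$ be the least $t\leq r_0$ such that $T_j$ is graphical about $y$ down to $t$. This function is lower semicontinuous by Proposition \ref{gmt}. Let $y_j$ minimize it, with minimum $t_j$. Then $t_j\leq t_j(z)\to0$.

The 4-fold $N$ is graphical down to $0$ about any limit point of the $y_j$. By Proposition \ref{neck} it is singular there, so $y_j\to z$. Passing to the limit in \eqref{decay} at a fixed radius gives $|u_N-u_{C_\infty}|_1\leq Kr^\delta$ for any limit $C_\infty$ of the $C_j$. So $C_\infty=C$, which proves (a).

For large $R$ and $j$ we have $|u_j|_1\leq\eps_0/2$ on $R\sigma_j\leq r\leq r_0/R$, by \eqref{decay}. The same holds on $r_0/R\leq r\leq2r_0$, because $T_j\to N$. The change of chart from $y_j$ to $y_j'$ consists of a translation by $O(\sigma_j)$ and a linear map tending to the identity. It changes $|u_j|_1$ on this range by $O(R^{-1})+o(1)$. This proves (c).

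If $t_j=0$, then \eqref{decay} holds down to $r=0$. Interior elliptic estimates and interpolation give the decay of all derivatives, so the singularity is conical.

Suppose that $t_j>0$. By Proposition \ref{gmt}, $t_j^{-1}T_j$ subconverges to a coassociative current in $\R^7$. By \eqref{decay} this is asymptotic to $C$, so by Theorem \ref{uniq} it is $A_b+y$ with $b\in V^+$. Move the centre by $O(t_j)$ to make $y=0$. By (c), $T_j$ is graphical about the new centre down to $Rt_j$.

If $b=0$, the convergence to $C$ is in $C^1$ on $t_j/4\leq r\leq2Rt_j$. Then $T_j$ is graphical about the new centre down to $t_j/2$, contradicting minimality. So $b\neq0$, and the convergence is in $C^1_{\rm loc}$ everywhere. We use the new centre and replace $t_j$ by $Rt_j$. The proofs of (a) and (c) apply unchanged.
\end{proof}

We next attach a smoothing parameter to each solution. Let $\mathcal{G}$ be the compact set of tangent planes of $C$. Every smoothing has tangent planes outside $\mathcal{G}$. In the Lawson--Osserman case, those along the core sphere are not graphs over $\H$. In the quadric case, $\Phi$ is nondegenerate on the tangent planes of $A_b$ and degenerate on those of $C$.

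All smoothings of $C$ have the same set of tangent planes. Choose $\kappa>0$ so that one of these is more than $\kappa$ from $\mathcal{G}$. Decrease $r_0$ so that the tangent planes of $N$ in $B_{2r_0}$ are within $\kappa/2$ of $\mathcal{G}$. In the fixed coordinates at $z$, define the measure
$$m_T=\max\{\operatorname{dist}(T_xT,\mathcal{G})-\kappa,0\}\,\|T\|\llcorner B_{r_0}.$$
If $m_T=0$, put $b(T)=0$. Otherwise let $\bar x$ be the barycentre of $m_T$, and let $b(T)\in V$ be the $m_T$-average of $\Phi(x-\bar x)$. We write $b_i(T)$ when $z=z_i$.

\begin{lem}\label{param}
On solutions near $(N,0)$, the function $b$ is continuous and takes values in $V^+$. It vanishes exactly when $T$ is singular near $z$. If $t_j^{-1}T_j\to A_b$ as in Proposition \ref{bubble}, then $b(T_j)=t_j^{3-\nu}(b+o(1))$.
\end{lem}

\begin{proof}
The corresponding measure on a smoothing $A_b$ is nonzero and compactly supported. It is invariant under $\Sp(1)$ or $-1$, so it has barycentre $0$ and the construction returns $b$.

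Consider a sequence as in Proposition \ref{bubble}. By \eqref{decay} and the convergence to $N$, the tangent planes of $T_j$ at distance at least $Rt_j$ from $y_j$ are within $3\kappa/4$ of $\mathcal{G}$, for large $R$ and $j$. So $m_{T_j}=0$ if $t_j=0$, and the asymptotic formula follows from $C^1$ convergence if $t_j>0$. Arguing by contradiction, we obtain the statements about the values and zeros of $b$ on a neighbourhood of $(N,0)$.

If $T$ is smooth near $z$, continuity at $T$ follows from Proposition \ref{gmt}(b). If $T$ is singular and $T_j\to T$, the support of $m_{T_j}$ shrinks to the singular point, so $b(T_j)\to0$.
\end{proof}

\section{Degeneration: analysis}

We now show that a solution is determined by its periods, and that the periods determine the $b_i$ to first order.

\subsection{Periods and residues}\label{periods}

The links are rational homology spheres. So every class in $H^2(\hat N;\R)$ has a unique closed and coclosed $L^2$ representative \cite{Lockhart}. This gives a splitting $H^2(\hat N;\R)=\cH^2_+\oplus\cH^2_-$, with projection $\pi_+$ to the first factor. By \eqref{stokes} and $|F|\leq K\|\beta\|^2$, a closed $L^2$ form satisfies $\int\beta\w\beta=[\beta]^2$.

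\begin{lem}\label{hodge}
Given $x\in\cH^2_+$ and an $L^2$ 2-form $e$ on $\hat N$, there is a unique closed $L^2$ form $\beta_{x,e}$ with $\beta_{x,e}^-=e^-$ and $\pi_+[\beta_{x,e}]=x$. It satisfies $\|\beta_{x,e}\|_{L^2}\leq K(|x|+\|e\|_{L^2})$.
\end{lem}

\begin{proof}
The inequality $\|\beta^+\|_{L^2}^2-\|\beta^-\|_{L^2}^2=[\beta]^2\leq(\pi_+[\beta])^2$ gives uniqueness and the estimate. Let $\mathcal{B}$ be the $L^2$ closure of the derivatives of compactly supported 1-forms. Then
$$L^2=\cH^2_+\oplus\cH^2_-\oplus\mathcal{B}\oplus*\mathcal{B}.$$
Hence $e^-=x'+\beta'-*\beta'$ with $x'\in\cH^2_-$ and $\beta'\in\mathcal{B}$. Take $\beta_{x,e}=x+x'+2\beta'$.
\end{proof}

Let $e$ be smooth and supported away from the singular points. Then $\beta=\beta_{x,e}$ is smooth, and is self-dual near $z_i$. In the cone metric it therefore satisfies $|\beta^-|\leq Kr^{\mu-1}|\beta|$. Its helicity is increasing and tends to $0$ along a sequence $s\to-\infty$, so it is non-negative. By Lemma \ref{hel}(b), the \emph{residue}
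$$\res_i(x,e)=\lim_{s\to-\infty}c(s)\in V_i$$
exists. We write $\res_i(x)=\res_i(x,0)$.

\begin{lem}\label{onto}
There is a finite-dimensional space $E$ of 2-forms on $M$, compactly supported away from the $z_i$, such that $(\res_1,\ldots,\res_n):\cH^2_+\oplus E\to\bigoplus V_i$ is surjective.
\end{lem}

\begin{proof}
Let $b\in V_i$ be a unit vector. Put $\beta_0=\d(\chi e^{\nu s}\gamma_b)$, where $\chi$ is a fixed cut-off equal to $1$ near $z_i$. Let $\chi_\varsigma$ be a cut-off which equals $1$ for $r\leq\varsigma$ and $0$ for $r\geq2\varsigma$. With anti-self-dual parts taken on $\hat N$, the form $e_\varsigma=-\chi_\varsigma\beta_0^-$ has $L^2$ norm $O(\varsigma^{\nu+\mu-1})$. So does $\beta_{0,e_\varsigma}$.

The closed form $\beta=\beta_0+\beta_{0,e_\varsigma}$ has compactly supported anti-self-dual part $e$, and equals $\beta_{0,e}$. Apply Lemma \ref{hel}(b) on $r\leq\varsigma$, and average the coefficient over a unit interval near $\log\varsigma$. This gives $\res_i(0,e)=b+O(\varsigma^{\mu-1})$. At the other singular points the same lemma, applied from a fixed radius, gives residues $O(\varsigma^{\nu+\mu-1})$.

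Do this for a basis of $\bigoplus V_i$ with $\varsigma$ small, and extend the forms $e$ to $M$.
\end{proof}

Let $N_0$ be $N$ with small balls about the $z_i$ removed. By the relative Poincar\'e lemma, $\varphi=\d\vartheta$ near $N_0$ with $\vartheta|_{N_0}=0$. If $(T,\eta)$ is a solution near $(N,0)$, then $T$ is a graph over $N_0$, and $\vartheta+\eta$ restricts to a closed form on it. We define the \emph{period}
$$p(T)=\pi_+\big[(\vartheta+\eta)|_T\big]\in\cH^2_+ .$$
It is a continuous function of $(T,\eta)$ by Proposition \ref{gmt}.

\subsection{The comparison estimate}

Fix a finite-dimensional space $E$ of 2-forms supported away from the $z_i$, and decrease $r_0$ so that their supports miss the balls $B_{4r_0}$. Put $W=\cH^2_+\oplus E$. We consider triples $(T,\eta,e)$ such that $e\in E$ and $(T,\eta+e)$ is a solution. To such a triple we associate $w=(p(T),e)\in W$.

\begin{thm}\label{compare}
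Given $\eps>0$, there is a neighbourhood of $(N,0,0)$ in which any two triples $(T,\eta,e)$ and $(T',\eta,e')$ with the same $\eta$ satisfy the following.
\begin{itemize}
\item[\emph{(a)}] If $w=w'$ then $T=T'$.
\item[\emph{(b)}] If $T$ is singular near $z_i$, then
$$|b_i(T')-\res_i(w'-w)|\leq\eps|w'-w|.$$
\end{itemize}
\end{thm}

\begin{proof}
It suffices to prove the statements along a subsequence of any sequence of such pairs tending to $(N,0,0)$. Put $d_j=|w_j'-w_j|$, so that $d_j\to0$. Let $\varphi_j=\varphi+\d(\eta_j+e_j)$.

\emph{Step 1: the flux.} At each singular point, apply Proposition \ref{bubble} to both sequences. This gives $(y_j,t_j)$ and $(y_j',t_j')$, and we set
$$\sigma_j=\max\{t_j,t_j',|y_j'-y_j|\}.$$
The two $\GG_2$ structures agree on the balls $B_{4r_0}$. Pull back by diffeomorphisms which are supported in the balls $B_{3r_0}$, tend smoothly to the identity, and agree with the charts at $y_j$ on $B_{2r_0}$. This does not change the periods, and it lets us assume that $y_j=0$ and $\varphi_j(0)=\varphi_0$.

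Let $\Omega_j$ be $\hat N$ with the regions $r<R\sigma_j$ removed. By Proposition \ref{bubble}(c), for large $R$ both cycles are graphs of sections $u_j$ and $u_j'$ over $\Omega_j$, and $|u_j|_1,|u_j'|_1\leq\eps_0$ on the necks. Using the flux for $\varphi_j$, define
$$\beta_j=\beta(u_j,u_j')+u_j'^*(e_j'-e_j).$$
This form is closed, and $\pi_+[\beta_j]=p(T_j')-p(T_j)$ by the homotopy formula. The first term has anti-self-dual part at most $\frac1{10}$ of its norm. The second is $O(d_j)$ and vanishes on the necks.

\emph{Step 2: the helicity at the inner end is non-negative.} Fix a singular point. If $\sigma_j=0$, then $\|\beta_j\|=O(e^{3s})$, so $F\to0$ as $s\to-\infty$. In this case put $F_j=0$.

Otherwise put $F_j=F(\log R\sigma_j)$. By Proposition \ref{bubble} and \eqref{decay}, we may assume that
$$\sigma_j^{-1}T_j\to A_b\quad\text{and}\quad\sigma_j^{-1}T_j'\to A_{b'}+y,$$
where $b,b'\in V^+$ and $(b,b',y)\neq0$. The convergence is in $C^1$ away from the vertex of any limit which is a cone.

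Suppose that the limits differ. By \eqref{models} and scaling, we can fix $R$ so large that
\begin{equation}\label{inner}
F_j\geq K^{-1}\sigma_j^6 .
\end{equation}

Suppose that the limits agree. Then $y=0$ and $b=b'\neq0$, so both rescaled cycles converge in $C^1_{\rm loc}$ to the smooth 4-fold $A_b$. Extend the tubular neighbourhood of $C$ from $r\geq R$ to one of $A_b$. Then $\beta_j$ extends as a closed flux form over $Y=\sigma_j(A_b\cap\bar B_R)$, and it satisfies \eqref{flux} there. The intersection form of $Y$ is negative definite, so \eqref{stokes} gives
\begin{equation}\label{inner2}
F_j\geq\int_Y\beta_j\w\beta_j\geq\tfrac12\int_Y|\beta_j|^2 .
\end{equation}

In all cases $F_j\geq0$. By Lemma \ref{hel}(a), $F\geq0$ along the whole neck.

\emph{Step 3: the global estimate.} Apply \eqref{stokes} to $\Omega_j$ and sum over the singular points:
$$\int_{\Omega_j}\beta_j\w\beta_j+\sum F_j=[\beta_j]^2\leq(\pi_+[\beta_j])^2\leq Kd_j^2.$$
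By Step 1, the integral is at least $\frac12\|\beta_j\|^2_{L^2}-Kd_j^2$. Hence
\begin{equation}\label{global}
\|\beta_j\|^2_{L^2(\Omega_j)}+\sum F_j\leq Kd_j^2.
\end{equation}

If $d_j=0$, then $u_j=u_j'$ on $\Omega_j$ by \eqref{flux}. The case \eqref{inner} cannot occur, and \eqref{inner2} shows that the cycles also agree inside each neck. This proves (a).

For (b) we may assume that $d_j>0$ and that $(w_j'-w_j)/d_j\to(x,e)$. By \eqref{global}, $\beta_j/d_j$ converges weakly on compact sets to a closed $L^2$ form on $\hat N$. On compact sets $T_j$ and $T_j'$ tend to $N$ in $C^1$, so by \eqref{flux} the limit has anti-self-dual part $e^-$. By Lemma \ref{hodge},
\begin{equation}\label{weak}
\beta_j/d_j\rightharpoonup\beta_{x,e}.
\end{equation}

\emph{Step 4: following the coefficient along the neck.} Suppose that $T_j$ is singular near $z_i$, so that $t_j=0$. If $\sigma_j>0$, the limits in Step 2 differ, so \eqref{inner} and \eqref{global} give $\sigma_j\leq Kd_j^{1/3}$.

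Let $C_j$ and $C_j'$ be the cones which Proposition \ref{neck} assigns to $u_j$ and $u_j'$. We compare them at radii $r\approx d_j^{1/6}$. There $(u_j'-u_j)/r$ has size $O(d_jr^{-3})=O(d_j^{1/2})$ in $L^2$, by \eqref{global}. By \eqref{decay}, each section is within $Kd_j^{\delta/6}$ of its cone. Thus
$$|u_{C_j'}-u_{C_j}|_1\leq Kd_j^{\delta/6}.$$

Put $\tau_j=\max\{\sigma_j,d_j^{1/(3-\nu)}\}$ and regard $\beta_j$ as a form on $C_j$. The least positive eigenvalue for $C_j$ is still $\nu$, and we identify its eigenspace with $V_i$ by orthogonal projection. By \eqref{flux}, Lemma \ref{hel} applies on $\log R'\tau_j\leq s\leq s_*$, for fixed $R'\geq R$ and $s_*$, with
$$\eps(s)=K\big(e^{\delta s}+(\tau_je^{-s})^\delta+d_j^{\delta/6}\big).$$
The interval has length $O(|\log d_j|)$, so $\int\eps$ is bounded. Also $F(s_*)\leq Kd_j^2$, by \eqref{global} and the monotonicity of $F$. We obtain
\begin{equation}\label{sharp}
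F(s)\leq Kd_j^2e^{2\nu s}.
\end{equation}
Writing $c_j$ for the coefficient of $\beta_j$, we also obtain, for fixed $R''>R'$ and $s\leq s_*-1$,
\begin{equation}\label{transport}
|c_j(s)-c_j(\log R''\tau_j)|\leq Kd_j\big(e^{\delta s}+(R'')^{-\delta}+o(1)\big).
\end{equation}

If $\tau_j=\sigma_j$, then \eqref{inner} and \eqref{sharp} give $\tau_j^{3-\nu}\leq Kd_j$. So in any case we may assume that $\tau_j^{3-\nu}/d_j\to\theta\in[1,\infty)$.

Now rescale by $\tau_j$. Then $T_j$ converges to $C$ and, along a subsequence, $T_j'$ converges to $A_b+y$ for some $b\in V_i^+$ and $y\in\R^7$. By \eqref{sharp}, the flux between the limits has helicity $O(e^{2\nu s})$. Hence $y=0$ by \eqref{models}, and the coefficient of this flux tends to $b$ at infinity. Using Lemma \ref{param},
$$\lim_{R''\to\infty}\lim_{j\to\infty}\frac{c_j(\log R''\tau_j)}{d_j}=\theta b=\lim_{j\to\infty}\frac{b_i(T_j')}{d_j}.$$
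On the other hand, \eqref{weak} gives
$$\lim_{s\to-\infty}\lim_{j\to\infty}\int_{s-1}^s\frac{c_j}{d_j}=\res_i(x,e).$$
By \eqref{transport} these two limits agree, which proves (b).
\end{proof}

\subsection{One smoothing}

The continuity argument in \S5 needs a single smooth solution to start from. We obtain it by adjusting the $\GG_2$ structure to fit a chosen 4-fold. This is the reason for allowing perturbations that are small only in $C^{1,a}$.

\begin{prop}\label{seed}
There are solutions $(X,\eta)$ arbitrarily close to $(N,0)$ with $X$ smooth and $p(X)=0$.
\end{prop}

\begin{proof}
We work near each singular point, at a small radius $\varsigma$. Write $\varphi-\varphi_0=\d\eta_0$ with $|\nabla^l\eta_0|=O(r^{2-l})$. With $\chi_\varsigma$ as in Lemma \ref{onto}, let $\varphi_\varsigma=\varphi-\d(\chi_\varsigma\eta_0)$. This equals $\varphi_0$ for $r\leq\varsigma$, and $\|\chi_\varsigma\eta_0\|_{C^{1,a}}=O(\varsigma^{1-a})$.

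Let $X$ equal $A_b$, with $b=\varsigma^4$, for $r\leq\varsigma$, and equal $N$ for $r\geq2\varsigma$. In between, interpolate the two sections using $\chi_\varsigma$. Then $\varphi_\varsigma|_X$ is closed and supported in $\varsigma\leq r\leq2\varsigma$. After rescaling this annulus to unit size, the form is $O(\varsigma^{\mu-1})$ in every $C^l$.

The annulus has $H^3_{\rm cs}\cong H^2(\Sigma;\R)=0$. So $\varphi_\varsigma|_X=\d\zeta$, where $\zeta$ is supported in a slightly larger annulus and obeys the same rescaled bounds. Pull $\zeta$ back to the tubular neighbourhood and cut it off in the fibres, away from $X$. In the original scale, this gives a 2-form $\tilde\zeta$ on $M$ with $\|\tilde\zeta\|_{C^{1,a}}=O(\varsigma^{\mu-1-a})$.

Then $X$ is coassociative for $\varphi+\d\eta$, where $\eta=-\chi_\varsigma\eta_0-\tilde\zeta$, and $\eta\to0$ as $\varsigma\to0$. Outside small balls we have $X=N$ and $\eta=0$, so $p(X)=0$.
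\end{proof}

\section{Applications}

\subsection{Moduli spaces}

Theorem \ref{main} is the case $E=0$ of the following result for families.

\begin{thm}\label{family}
Let $E$ be a finite-dimensional space of 2-forms supported away from the $z_i$. Theorem \ref{main} holds with $\cH^2_+$ replaced by $W=\cH^2_+\oplus E$, with cycles replaced by pairs $(T,e)$ such that $T$ is coassociative for $\varphi+\d(\eta+e)$, and with $p$ replaced by $w$.
\end{thm}

\begin{proof}
We may enlarge $E$ and restrict afterwards. By Lemma \ref{onto}, we may therefore write $W=W_0\oplus V_1\oplus\cdots\oplus V_n$ so that $\res_i$ is the coordinate $w_i$. Since $\eps$ is arbitrary, we may use the maximum of the norms on the summands, assume $\eps\leq\frac1{100}$, and allow fixed multiples of $\eps$ in the conclusion.

\emph{Step 1: properness.} Let $\cU$ be an open flat ball about $N$. Take it so small that Theorem \ref{compare} and Lemma \ref{param} hold on its closure for small $\eta$ and $e$. For fixed $\eta$, the pairs $(T,e)$ with $T\in\bar\cU$ and $e$ in a small closed ball form a compact set, on which $w$ is continuous and injective. When $\eta=0$, the map $w$ is therefore bounded away from zero on the pairs with $T\in\bar\cU\setminus\cU$. Moreover, Theorem \ref{compare}(b) with $T=N$ gives $|b_i-w_i|\leq\eps|w|$.

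By compactness we can choose $\rho>0$, and then a convex neighbourhood of $\eta=0$, so that every pair with $T\in\bar\cU$ and $|w|\leq\rho$ has $T\in\cU$ and satisfies
\begin{equation}\label{near}
|b_i-w_i|\leq2\eps\rho .
\end{equation}
The map $w$ is a homeomorphism from the set of these pairs onto a compact set $I_\eta\subseteq W$. We regard the $b_i$ as continuous functions on $I_\eta$. Let $S_i=\{b_i=0\}$, the set of pairs which are singular near $z_i$.

A smooth $T$ is obtained from $N_0$ by attaching negative definite pieces along rational homology spheres. So $b^2_+(T)=b^2_+(\hat N)$. By Theorem \ref{mclean} and invariance of domain, the set $I_\eta\setminus\bigcup S_i$ is open in $\{|w|<\rho\}$.

\emph{Step 2: the walls.} If $w,w'\in S_i$, Theorem \ref{compare}(b) gives $|w_i'-w_i|\leq\eps|w'-w|$. So on $S_i$ the coordinate $w_i$ is an $\eps$-Lipschitz function of the other coordinates. By \eqref{near} it is bounded by $2\eps\rho$. Extend it to a $2\eps$-Lipschitz function $g_i$ on $W$ with the same bound, and put $f_i=w_i-g_i$. Then
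$$S_i\subseteq\{f_i=0\}.$$
If $\eta=0$, then $0\in S_i$, so $f_i(0)=0$.

The map $\Theta=(w_0,f_1,\ldots,f_n)$ is a bi-Lipschitz homeomorphism of $W$ which moves points by at most $2\eps\rho$. We work in the box $Q=\{|\Theta|<\rho/2\}$, which contains the ball of radius $\rho/4$.

The complement in $Q$ of the sets $\{f_i=0\}$ has $2^k$ components, distinguished by the signs of $f_1,\ldots,f_k$. In each of these chambers $I_\eta$ is open and closed. A chamber in which some $f_i<0$ contains points with $w_i<-2\eps\rho$. These are not in $I_\eta$, by \eqref{near} and $b_i\geq0$. So the only chamber that can meet $I_\eta$ is the positive one, which we call $O$.

\emph{Step 3: the positive chamber is filled.} Let $w_*$ be the point with $w_0=0$ and $w_i=\rho/4$ for all $i\geq1$. It lies in $O$ for every $\eta$, and by \eqref{near} any cycle with $w=w_*$ is smooth.

Proposition \ref{seed} gives $\eta_*$ in our neighbourhood such that $I_{\eta_*}$ contains a neighbourhood of $0$. This set meets a chamber, so $w_*\in I_{\eta_*}$.

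Join $\eta_*$ to a given $\eta$ by a segment $\eta_\theta$. The set of $\theta$ with $w_*\in I_{\eta_\theta}$ is closed by Proposition \ref{gmt}. It is open by Theorem \ref{mclean} and invariance of domain, applied to the injective map $(T,e,\theta)\mapsto(w,\theta)$. Hence $w_*\in I_\eta$. It follows that $I_\eta$ contains $O$, and so contains
$$\bar O\cap Q=\{f_1\geq0,\ldots,f_k\geq0\}\cap Q.$$

\emph{Step 4: the walls consist of singular cycles.} Let $i\leq k$. Take a point of $\bar O\cap Q$ at which $f_i=0$ and all the other $f_l$ are nonzero. If it were not in $S_i$, it would be a smooth cycle and hence an interior point of $I_\eta$. Then $I_\eta$ would meet a negative chamber, which is impossible. Such points are dense in $\{f_i=0\}\cap\bar O\cap Q$, and $S_i$ is closed, so this whole set lies in $S_i$.

Let $i>k$, and take a point of $\bar O\cap Q$ with $f_i=0$. Consider the disc $|f_i|\leq\rho/3$ through it, on which the other components of $\Theta$ are constant. The disc lies in $I_\eta$, and $|b_i-f_i|\leq4\eps\rho$ on it. So $b_i$ has winding number one on its boundary and vanishes somewhere inside. By Step 2, the zero can only be the centre.

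\emph{Step 5: nothing lies beyond the walls.} Suppose that $w'\in I_\eta\cap Q$, and that the least of $f_1(w'),\ldots,f_k(w')$ is $f_i(w')=-m<0$. Define $w$ by replacing the negative values among these by $0$, keeping the other components of $\Theta$ fixed. By Step 4, $w\in S_i$. Also $|w'-w|\leq2m$. Theorem \ref{compare}(b) gives
$$b_i(w')\leq w_i'-w_i+2\eps m\leq-m+6\eps m<0,$$
which is impossible. Thus $I_\eta\cap Q=\bar O\cap Q$.

Restricting to the ball of radius $\rho/4$ gives (a). Part (b) follows from Step 4 and Proposition \ref{bubble}.
\end{proof}

Corollary \ref{maincor}(a) is the case $k=0$ of Theorem \ref{main}. For Corollary \ref{maincor}(b), take $E=0$ in the proof above and use $\Theta$ as coordinates on $Q$.

\begin{remark}
Comparing a point of $I_\eta\cap Q$ with its projection to $\{f_i=0\}$, as in Step 5, gives $|b_i-f_i|\leq6\eps|f_i|$. So the size of the neck is comparable to $|f_i|^{2/5}$ at a Lawson--Osserman point and to $|f_i|^{1/2}$ at a node. In particular, $N$ is a limit of smooth $\varphi$-coassociative 4-folds whenever some $x\in\cH^2_+$ has $\res_i(x)>0$ for $i\leq k$ and $\res_i(x)\neq0$ for $i>k$.
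\end{remark}

\subsection{Examples}

The two examples below prove Proposition \ref{examples}.

\begin{ex}
Let $C$ be the Lawson--Osserman cone. Close up $C\cap\bar B_2$ by attaching a 4-ball along its boundary, and extend the cone metric over the ball. Call the result $N$. Then $\hat N\cong\R^4$, so $\cH^2_+=0$.

Along the zero section of $\Lambda^2_+T^*\hat N$ there is a natural $\GG_2$ structure for which $\hat N$ is coassociative. Identify a tubular neighbourhood of $C\cap\{\frac12<r<2\}$ with part of this bundle, so that the natural structure agrees with $\varphi_0$ along $C$. Let $M$ be the union of $B_1$ and a thin neighbourhood of the rest of the zero section.

The natural 3-form pulls back to zero on $\hat N$. It is therefore locally the value along $\hat N$ of $\d\vartheta$, for a 2-form $\vartheta$ vanishing at the points of $\hat N$. Over the conical part we can take $\d\vartheta=\varphi_0$, by the relative Poincar\'e lemma. These conditions on the 1-jet of $\vartheta$ are preserved by partitions of unity. After shrinking $M$, we obtain a closed $\GG_2$ structure $\varphi$ which extends $\varphi_0|_{B_1}$ and makes $N$ coassociative.

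By Lemma \ref{onto}, there is a compactly supported 2-form $e$ with $\res_1(0,e)=1$. Apply Theorem \ref{family} with $E=\R e$ and $\eta=0$. For small $t$, the number $f_1(te)$ has the sign of $t$. So the structure $\varphi+t\,\d e$ has no coassociative cycle near $N$ for $t<0$, and has only $N$ for $t=0$. For $t>0$ it has exactly one. This cycle is the disc bundle of Euler number $-1$ closed up by a ball, so it is $\overline{\C\mathbb{P}}{}^2$, which has $b^2_+=0$ and is rigid.
\end{ex}

\begin{remark}
In this example the cone is stable in the sense of \cite{LotayStab} and $H^2(\Sigma)=0$, but $N$ has no smoothing for $\varphi$. So the analytic obstruction to gluing is a real one. In particular, Proposition 1.1 of the arXiv version of \cite{Lotay}, which derives the matching condition from stability and a topological condition, needs a further hypothesis. We have not used that proposition or any gluing theorem.
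\end{remark}

\begin{ex}
Consider Joyce's orbifold $T^7/\Gamma$ \cite[\S12.2]{JoyceBook}, where $T^7=\R^7/\mathbb{Z}^7$ and $\Gamma$ is generated by
\begin{align*}
\iota_1(x)&=(x_1,x_2,x_3,-x_4,-x_5,-x_6,-x_7),\\
\iota_2(x)&=(x_1,-x_2,-x_3,x_4,x_5,\tfrac12-x_6,-x_7),\\
\iota_3(x)&=(-x_1,x_2,-x_3,x_4,\tfrac12-x_5,x_6,\tfrac12-x_7).
\end{align*}
The slab $0<x_7<\frac14$ is preserved by $\iota_1\iota_2$, which acts freely, and is moved off itself by the other nontrivial elements of $\Gamma$. Its image is $(0,\frac14)\times Y$, where $Y=T^6/\langle\iota_1\iota_2\rangle$ is a flat Calabi--Yau 3-fold with holomorphic volume form $\Omega$. The K\"ahler class is rational, so $Y$ is projective.

Choose $n$ points of $Y$ and a sufficiently ample line bundle $L$. By Bertini's theorem, there is a section $\sigma$ of $L$ whose 2-jet at each chosen point is $z_1^2+z_2^2+z_3^2$ in unitary coordinates, and whose zero set is smooth elsewhere. This zero set, placed in $\{\frac18\}\times Y$, is a coassociative 4-fold $N$ with $n$ nodes.

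For any section $\sigma'$ of $L$, the real part of the Poincar\'e residue of $\sigma'\Omega/\sigma$ lies in $\cH^2_+$. Its residue at a node is the image of the value of $\sigma'$ there under a real-linear isomorphism. These values can be prescribed freely, so $(\res_1,\ldots,\res_n)$ is surjective.

Joyce's resolution of $T^7/\Gamma$ carries structures $\varphi_t$ with holonomy $\GG_2$ for small $t>0$. On a fixed neighbourhood of $\{\frac18\}\times Y$, the difference $\varphi_t-\varphi_0$ is exact and tends to zero in $C^1$ as $t\to0$; this follows from Platt's estimate, as stated in \cite[\S2]{DPW}. By elliptic theory it has a primitive tending to zero in $C^{1,a}$ on a smaller neighbourhood.

Corollary \ref{maincor}(b) now applies to $\varphi_t$ for small $t$. The $\varphi_t$-coassociative cycles near $N$ form a space $\C^n\times\R^{b^2_+(\hat N)-2n}$. A cycle has one node for each vanishing complex coordinate and is otherwise smooth. In particular, some of these cycles have exactly $n$ nodes.
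\end{ex}

\begin{thebibliography}{99}
\small

\bibitem{AA} W.~K. Allard and F.~J. Almgren, \emph{On the radial behavior of minimal surfaces and the uniqueness of their tangent cones}, Ann. of Math. 113 (1981), 215--265.

\bibitem{Almgren} F.~J. Almgren, \emph{Almgren's Big Regularity Paper}, World Scientific, 2000.

\bibitem{Baraglia} D. Baraglia, \emph{Moduli of coassociative submanifolds and semi-flat $G_2$-manifolds}, J. Geom. Phys. 60 (2010), 1903--1918.

\bibitem{Bera} G. Bera, \emph{Deformations and desingularizations of conically singular associative submanifolds}, arXiv:2310.01741.

\bibitem{Bombieri} E. Bombieri, \emph{Regularity theory for almost minimal currents}, Arch. Rational Mech. Anal. 78 (1982), 99--130.

\bibitem{DZ} Q. Ding and L. Zhang, \emph{Integrability of Lawson--Osserman cone and its applications}, arXiv:2605.24916.

\bibitem{DY} W. Ding and Y. Yuan, \emph{Resolving the singularities of the minimal Hopf cones}, J. Partial Differential Equations 19 (2006), 218--231.

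\bibitem{DS} F. Duzaar and K. Steffen, \emph{Optimal interior and boundary regularity for almost minimizers to elliptic variational integrals}, J. Reine Angew. Math. 546 (2002), 73--138.

\bibitem{DPW} S. Dwivedi, D. Platt and T. Walpuski, \emph{Associative submanifolds in Joyce's generalised Kummer constructions}, arXiv:2202.00522.

\bibitem{EFM} N. Edelen, L.~A. Franco Reyna and P. Minter, \emph{Entire area-minimizing surfaces in $\mathbf{R}^n$ of density two are quadratic or planar}, arXiv:2606.15795.

\bibitem{ES} N. Edelen and L. Spolaor, \emph{Regularity of minimal surfaces near quadratic cones}, Ann. of Math. 198 (2023), 1013--1046.

\bibitem{Englebert} G. Englebert, \emph{Conically singular Cayley submanifolds III: Fibrations}, arXiv:2407.20415.

\bibitem{HL} R. Harvey and H.~B. Lawson, \emph{Calibrated geometries}, Acta Math. 148 (1982), 47--157.

\bibitem{Imagi} Y. Imagi, \emph{Surjectivity of a gluing construction in special Lagrangian geometry}, arXiv:1112.4309.

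\bibitem{JoyceBook} D.~D. Joyce, \emph{Compact Manifolds with Special Holonomy}, Oxford University Press, 2000.

\bibitem{JoyceRiem} D.~D. Joyce, \emph{Riemannian Holonomy Groups and Calibrated Geometry}, Oxford University Press, 2007.

\bibitem{King} J.~R. King, \emph{The currents defined by analytic varieties}, Acta Math. 127 (1971), 185--220.

\bibitem{Kovalev} A. Kovalev, \emph{Coassociative K3 fibrations of compact $G_2$-manifolds}, arXiv:math/0511150.

\bibitem{LO} H.~B. Lawson and R. Osserman, \emph{Non-existence, non-uniqueness and irregularity of solutions to the minimal surface system}, Acta Math. 139 (1977), 1--17.

\bibitem{LW} X. Li and Z. Wang, \emph{Stationary integral cycles asymptotic to a pair of transverse oriented $n$-planes at infinity}, arXiv:2611.14410.

\bibitem{Lockhart} R. Lockhart, \emph{Fredholm, Hodge and Liouville theorems on noncompact manifolds}, Trans. Amer. Math. Soc. 301 (1987), 1--35.

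\bibitem{LotayDesing} J.~D. Lotay, \emph{Desingularization of coassociative 4-folds with conical singularities}, arXiv:math/0611183.

\bibitem{LotayAC} J.~D. Lotay, \emph{Deformation theory of asymptotically conical coassociative 4-folds}, Proc. London Math. Soc. 99 (2009), 386--424.

\bibitem{LotayStab} J.~D. Lotay, \emph{Stability of coassociative conical singularities}, arXiv:0910.5092.

\bibitem{Lotay} J.~D. Lotay, \emph{Desingularization of coassociative 4-folds with conical singularities: obstructions and applications}, arXiv:1209.5116.

\bibitem{McLean} R.~C. McLean, \emph{Deformations of calibrated submanifolds}, Comm. Anal. Geom. 6 (1998), 705--747.

\bibitem{Simon} L. Simon, \emph{Isolated singularities of extrema of geometric variational problems}, in Harmonic Mappings and Minimal Immersions, Lecture Notes in Math. 1161, Springer, 1985, 206--277.

\bibitem{Stoll} W. Stoll, \emph{The growth of the area of a transcendental analytic set I, II}, Math. Ann. 156 (1964), 47--78 and 144--170.

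\end{thebibliography}

\end{document}
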